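\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\U}{\mathcal U}
\newcommand{\jp}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Exact Asymptotics for Ionization by a Laser Field:\\ a Proof of the Keldysh Formula}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the formula of Keldysh and of Perelomov, Popov and Terent'ev for ionization by a linearly polarized field, with its exact prefactor and for every value of the Keldysh parameter. The frequency and the amplitude tend to zero in a fixed ratio, so the number of absorbed photons diverges. For hydrogen, or any one-electron atom or molecule, in a pulse with nonnegative spectrum, we obtain the ionization probability including its Coulomb correction. We also obtain the final energy distribution and the fraction of electrons captured into Rydberg states. For a compactly supported potential with one bound state in a monochromatic field, the survival probability is $e^{-\Gamma t}+o(1)$ uniformly in $t\ge0$, with $\Gamma$ the predicted rate. The atom enters only through its binding energy, its residual charge and the amplitude of the tail of its bound state.
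\end{abstract}

\section{Introduction}

How fast an oscillating field frees a bound electron is a basic question of atomic physics. When the amplitude tends to zero at fixed frequency, the answer is given by the golden rule or its $n$-photon version, and there is a rigorous theory \cite{Y,GY,SW}. Intense infrared lasers work in another regime. Many photons are needed, and the quiver energy of the electron is comparable to its binding energy, so no fixed order of perturbation theory applies. Keldysh \cite{K} proposed a formula for this regime which interpolates between tunneling and multiphoton absorption. Perelomov, Popov and Terent'ev (PPT) found its prefactor \cite{PPT} and its Coulomb correction \cite{PP}. These formulas and their versions for pulses are the basis of strong field physics; see the reviews \cite{Po,KMPP}. They are derived by dropping the binding potential once the electron has left the bound state, and restoring its Coulomb tail along a classical path in imaginary time. The error is not estimated.

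Rigorous work beyond perturbation theory has answered other questions. Costin, Lebowitz and Rokhlenko \cite{CLR} analyzed a modulated delta well at all amplitudes and frequencies. Complete ionization was then proved for a delta well in a dipole field \cite{CLS} and for Coulomb systems with compactly supported forcing \cite{CLT}. Limits of very intense pulses are treated in \cite{FKS}. For a static field, the tunneling rate of hydrogen is a theorem of Harrell and Simon \cite{HS}. Exponential bounds in the adiabatic theorem are known in great generality \cite{Ma,Ne}, and sharp asymptotics are known for transitions between discrete levels \cite{JKP,HJ}. We know of no earlier proof of the Keldysh formula, or even of its exponent, for hydrogen or for a general class of potentials.

Here we prove the formula for hydrogen and all other one-electron Coulomb systems in a pulse, and for short range systems in a periodic field. The authors of \cite{CLR} found that their model reproduces several features of real ionization curves, and asked why such features should be universal. Our theorems establish universality in the many-photon limit: the leading asymptotics depends on the potential only through a few numbers that can be read off far from the nucleus.

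\subsection{Description of the model}

In units $\hbar=2m=1$ the unperturbed Hamiltonian on $L^2(\R^3)$ is
\begin{equation}\label{H}
H=-\Delta+V,\qquad V\in L^2_{\rm loc}\ \text{real},\qquad V(x)=-\frac Z{|x|}+O(|x|^{-2})\quad(|x|\to\infty),
\end{equation}
with $Z\ge0$. Let $\phi$ be a normalized eigenfunction with eigenvalue $-\kappa^2<0$, let $P$ be the eigenprojection, and put $\nu=Z/2\kappa$. We assume
\begin{equation}\label{dip}
Px_1\phi=0 .
\end{equation}
For a simple eigenvalue, and for the parabolic states of hydrogen, this is only a choice of origin. Define $\mathcal C$ by
\begin{equation}\label{C}
\lim_{\mu\uparrow\kappa}(\kappa^2-\mu^2)^{\nu+1}\int e^{\mu x_1}\phi(x)\,dx=4\pi(2\kappa)^\nu\,\nu!\;\mathcal C,\qquad \nu!=\int_0^\infty u^\nu e^{-u}du .
\end{equation}
The limit is shown to exist in Section~\ref{s:packet}. If $\phi(x)=(c(x/|x|)+o(1))|x|^{\nu-1}e^{-\kappa|x|}$ with $c$ continuous, then $\mathcal C=c(e_1)$. For a positive ground state $\mathcal C>0$. Indeed $|x|^{\nu-1}e^{-\kappa|x|}(1+|x|^{-1/2})$ is a subsolution for $H+\kappa^2$ at large $|x|$, so by the maximum principle $\phi$ dominates a positive multiple of it there. For the ground state of hydrogen, $Z=2$, $\kappa=\nu=1$ and $\mathcal C=\pi^{-1/2}$.

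In the field the Hamiltonian is
\[
H(t)=H-\omega F(\omega t)\,x_1,\qquad F(s)=\int_{[0,\infty)}\cos(ks)\,d\mathsf m(k),
\]
where $\mathsf m\ne0$ is a positive measure. We always write $s=\omega t$, and consider two cases.
\begin{itemize}
\item[(P)] \emph{A pulse.} $F$ is entire, and in each horizontal strip it is $O(e^{-c(\Re s)^2})$ for some $c>0$. Examples are $F_0e^{-s^2/n^2}\cos s$ and $F_0\frac d{ds}(e^{-s^2/n^2}\sin s)$.
\item[(M)] \emph{A monochromatic field.} $F(s)=F_0\cos s$ with $F_0>0$.
\end{itemize}
We keep $F$ fixed and let $\omega\to0$. The Keldysh parameter $\gamma=\kappa/F(0)$ is then a fixed, arbitrary positive number.

Let $A(s)=\int_0^sF$ and $p=-i\nabla$. The gauge factor $e^{iA(s)x_1}$ turns $H(t)$ into $(p+A(s)e_1)^2+V$, a smooth family with domain $H^2$. So there is a unitary propagator $U(t,t')$. We write $U_0(t,t')$ for the propagator with $V=0$.

The function $a(\sigma)=-iA(i\sigma)=\int k^{-1}\sinh(k\sigma)\,d\mathsf m(k)$ is odd and increasing, and strictly convex for $\sigma>0$. Define $\sigma_*$ by $a(\sigma_*)=\kappa$, and set
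\begin{gather*}
S_*=\int_0^{\sigma_*}(\kappa^2-a^2)\,d\sigma,\qquad F_*=a'(\sigma_*),\qquad \sigma_\parallel=\sigma_*-\kappa/F_*>0,\\
X(u)=2\int_{\sigma_*-u}^{\sigma_*}a,\qquad X_*=X(\sigma_*),\qquad
\mathcal Q=(2\kappa\sigma_*)^\nu\exp\int_0^{\sigma_*}\Big(\frac Z{X(u)}-\frac\nu u\Big)du .
\end{gather*}
Here $X$ is the classical path under the barrier and $\mathcal Q$ is the Coulomb correction. The results are expressed through
\begin{equation}\label{P}
\mathcal P_\omega=\frac{\pi^{3/2}\,\mathcal Q^2}{\sqrt2\,\kappa F_*\sigma_*\sqrt{\sigma_\parallel}}\;\omega^{\frac12-2\nu}\,e^{-2S_*/\omega}.
\end{equation}
For $F=F_0\cos s$ one finds $\sigma_*=\operatorname{arsinh}\gamma$, $\mathcal Q=(4\kappa^2/F_0)^\nu$ and Keldysh's exponent
\[
S_*=\kappa^2\Big[\Big(1+\frac1{2\gamma^2}\Big)\operatorname{arsinh}\gamma-\frac{\sqrt{1+\gamma^2}}{2\gamma}\Big].
\]
Finally, let $q\in\R^3$ be a Gaussian vector with density proportional to $e^{-2\sigma_\parallel q_1^2-2\sigma_*(q_2^2+q_3^2)}$, and let $\varrho$ be the density of $|q|^2$. It is continuous, vanishes on $(-\infty,0]$, is positive on $(0,\infty)$ and decays exponentially.

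\section{Results}

In case (P) let $\psi(t)$ be the solution with $\psi(t)-e^{i\kappa^2t}\phi\to0$ as $t\to-\infty$. The state after the pulse is $\psi_+=\lim_{t\to\infty}e^{iHt}\psi(t)$. Note that $A(\infty)=\frac12\int_\R F\ge0$.

\begin{theorem}\label{t1}
Assume \eqref{H}, \eqref{dip} and {\rm(P)}. For every sufficiently small fixed $b>0$,
\begin{equation}\label{main}
\|1_{[-b,\infty)}(H)\psi_+\|^2=\big(|\mathcal C|^2+o(1)\big)\,\mathcal P_\omega\qquad(\omega\to0).
\end{equation}
If $A(\infty)>0$, the same holds for $b=0$, that is, for the ionization probability. If $A(\infty)=0$, put $X_\infty=X_*+2\int_0^\infty A>0$. Then for every real $E$
\begin{equation}\label{dist}
\|1_{[\omega E,\infty)}(H)\psi_+\|^2=\Big(|\mathcal C|^2\int_{E+Z/X_\infty}^\infty\varrho(u)\,du+o(1)\Big)\,\mathcal P_\omega .
\end{equation}
\end{theorem}

The case $E=0$ of \eqref{dist} is the ionization probability for a pulse with no net impulse. The remaining fraction $\int_0^{Z/X_\infty}\varrho$ of \eqref{main} ends in Rydberg states with binding energy of order $\omega$.

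\begin{theorem}\label{t2}
Assume {\rm(M)}. Let $V$ be bounded and compactly supported. Suppose that $H$ has exactly one bound state $\phi>0$, with energy $-\kappa^2<0$, and that $Hu=0$ has no nonzero solution with $\jp x^{-1}u\in L^2$. Choose the origin so that \eqref{dip} holds, and let $\mathcal C_-$ be the constant \eqref{C} for the direction $-e_1$. Then
\[
\lim_{\omega\to0}\ \sup_{t\ge0}\Big|\,|\jp{\phi,U(t,0)\phi}|^2-e^{-\Gamma t}\Big|=0,
\]
where
\begin{equation}\label{Gamma}
\Gamma=\frac\omega{2\pi}\,(\mathcal C^2+\mathcal C_-^2)\,\mathcal P_\omega\sum_{n\in\mathbb Z}\varrho(n-n_0),\qquad n_0=\frac{\kappa^2+F_0^2/2}\omega .
\end{equation}
\end{theorem}

This is the PPT rate. Its $n$th term describes the absorption of $n$ photons, and the sum lies between two positive constants. No frequencies are excluded.

The heuristic derivations continue the bound state to the complex time $s=i\sigma_*$. This is hard to justify for the true solution, since its exponentially small components of high energy are amplified by the continuation. We instead continue each frequency component only as far as its own Keldysh time. An inequality for the action (Section~\ref{s:action}) then lets us construct a dressed state that solves the Schr\"odinger equation up to an explicit source (Sections~\ref{s:complex} and~\ref{s:dressed}). The source emits a Gaussian packet (Section~\ref{s:packet}), and unitarity does the rest. The complex paths are those of the imaginary time method \cite{PPT,PP,Po}. Exponential weights in the energy were used in adiabatic theory by Martinez \cite{Ma}, and path integral estimates of tails go back to \cite{CS}.

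\subsection{An inequality for the action}\label{s:action}

For real $b$ put $S(b)=\max_{\sigma\ge0}\int_0^\sigma(b-a^2)$. Thus $S(b)=0$ for $b\le0$. For $b>0$ the maximum is attained at the point $L(b)$ where $a^2=b$, and $S(\kappa^2)=S_*$. With $\bar a$ the mean of $a$ over $[\rho,\rho+\sigma]$, let
\[
\mathcal V(\rho,\sigma)=\int_\rho^{\rho+\sigma}(a-\bar a)^2=\frac1{2\sigma}\iint_{[\rho,\rho+\sigma]^2}(a(u)-a(u'))^2\,du\,du' .
\]
By convexity,
\begin{equation}\label{conv}
F(0)\sigma\le a(\sigma)\le F_*\sigma,\qquad \mathcal V(0,\sigma)\le\int_0^\sigma a^2\le\tfrac13\sigma a(\sigma)^2\qquad(0<\sigma\le\sigma_*).
\end{equation}
Our weight, as a function of the absorbed energy $E$, is
\[
\Xi(E)=S_*-S(\kappa^2-E_+)+c|E|,\qquad E_+=\max(E,0).
\]

\begin{lemma}\label{l:action}
There is $c\in(0,\frac12)$, depending only on $F$ and $\kappa$, with the following property. Let $E<\kappa^2$, $E'\in\R$, $b=\kappa^2-E$, $\beta=\kappa^2-E_+$ and $0<\sigma\le L(\beta)$. Then for some $\rho$ with $|\rho|\le\sigma_*+1$,
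\begin{equation}\label{act}
-b\sigma-(E'-E)\rho+\mathcal V(\rho,\sigma)+\Xi(E')-\Xi(E)\le-cb\sigma-c|E'-E| .
\end{equation}
\end{lemma}

\begin{proof}
Write $L=L(\beta)$. The double integral and \eqref{conv} give $|\partial_\rho\mathcal V|\le C\sigma^3\le C_0\beta\sigma$ for $|\rho|\le\sigma_*+1$. The mean of $a$ over $[L-\sigma,L]$ is at least its mean over $[0,L]$, which is at least $F(0)\sqrt\beta/2F_*$. Hence
\[
\mathcal V(L-\sigma,\sigma)\le\int_{L-\sigma}^La^2-c_0\beta\sigma,\qquad c_0=\frac{F(0)^2}{4F_*^2}\le\frac14 .
\]
Take $c=c_0/(1+2C_0)$.

If $E'\ge E$, choose $\rho=L-\sigma+2c$ and put $\beta'=\kappa^2-E'_+$. Then $0\le\beta-\beta'\le E'-E$ and $\Xi(E')-\Xi(E)\le S(\beta)-S(\beta')+c(E'-E)$. Also
\[
-\beta\sigma-(\beta-\beta')(L-\sigma)+\int_{L-\sigma}^La^2=-S(\beta)+\int_0^{L-\sigma}(\beta'-a^2)\le-S(\beta)+S(\beta').
\]
So the left side of \eqref{act} is at most $-(b-\beta)\sigma-(c_0-2cC_0)\beta\sigma-c(E'-E)$, which suffices.

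If $E'<E$, choose $\rho=-2c$. Then $\Xi(E')-\Xi(E)\le c|E'-E|$ and $\mathcal V(\rho,\sigma)\le(\frac13+2cC_0)\beta\sigma\le\frac7{12}b\sigma$, and \eqref{act} follows.
\end{proof}

Because of the term $c|E|$, we can fix $b_1\in(0,\kappa^2/2)$ so small that
\begin{equation}\label{b1}
\Xi(\kappa^2-b_1)>S_* .
\end{equation}

\subsection{Propagation in complex time}\label{s:complex}

Split $V=W+\tilde V$, where $W=V1_{|x|\le R}$ and $R$ is so large that $|\tilde V|\le\delta$ and the asymptotics in \eqref{H} applies for $|x|>R$. We take $\delta\le cb_1/2$ with $(\kappa^2-\delta)\sigma_*>S_*$. In Section~\ref{s:packet} we also require $\delta$ to be below finitely many positive numbers that depend only on $F$ and $\kappa$. Case (M) will always mean the setting of Theorem~\ref{t2}, where $\tilde V=0$ and $\delta=\nu=0$. Put
\[
\tilde H=-\Delta+\tilde V\ge-\delta,\qquad \mathcal K=L^2(|x|\le R),\qquad g^0=-W\phi\in\mathcal K ,
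\]
so that $\phi=(\tilde H+\kappa^2)^{-1}g^0$. The letters $C,c'$ denote positive constants independent of $\omega$, and $\omega$ is small. A quantity is \emph{negligible} if it is $O(e^{-(S_*+c')/\omega})$.

For $\Im t'>\Im t$, the Fourier multiplier $\exp(-i\int_{t'}^t(p+A(\omega u)e_1)^2du)$ is bounded. The Dyson series in $\tilde V$ along the segment from $t'$ to $t$ therefore defines a propagator $\tilde U(t,t')$ for $(p+Ae_1)^2+\tilde V$, holomorphic in both times. For $g\in\mathcal K$ and $\tau>0$ let
\[
\U(s,\tau)g=e^{iA(s)x_1}\,\tilde U(t,t+i\tau)\,e^{-iA(s+i\omega\tau)x_1}g .
\]
This lies in $L^2$ for real $s$, and is entire in $s$ with values in $L^2_{\rm loc}$. The operator $H(t)-W-i\partial_t$ acts on $e^{-iz(t+i\tau)}\U(s,\tau)g$ as $-\partial_\tau$. Hence, for real $t$,
\begin{equation}\label{param}
(H(t)-W-i\partial_t)\Big[e^{-izt}\int_0^\ell e^{z\tau}\U(s,\tau)g\,d\tau\Big]=e^{-izt}\big[g-e^{z\ell}\U(s,\ell)g\big].
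\end{equation}
Without its gauge factor the bracket on the left is $C^1$ in $L^2$, and so, by the equation, continuous in $H^2$. Duhamel's formula thus applies to it and to absolutely convergent superpositions of such functions.

Let $B_v$ be Brownian motion with generator $\Delta$, started at $y$. The Feynman--Kac formula \cite{Si} reads
\begin{equation}\label{FK}
\begin{gathered}
\jp{u,\U(s,\tau)g}=\int g(y)\,\E_y\Big[\bar u(B_\tau)\,e^{\mathcal I-\int_0^\tau\tilde V(B_v)dv}\Big]dy,\\
\mathcal I=\omega\int_0^\tau F(s+i\omega(\tau-v))B^1_v\,dv .
\end{gathered}
\end{equation}
We often use the following consequence of the Schwarz inequality. If $Y$ is a translate of $B_\tau$ and $M$ is any random variable, then
\begin{equation}\label{CS}
\Big|\int g(y)\,\E_y[\bar u(Y)M]\,dy\Big|\le C\tau^{-3/4}\|u\|\,\|g\|\sup_{|y|\le R}(\E_y|M|^2)^{1/2}.
\end{equation}
For real $s$ put $f(s)=\sup_{|v|\le2\sigma_*+1}|F(s+iv)|$. For $\omega\tau\le\sigma_*$ we have $|\mathcal I|\le\sigma_*f(s)\sup_{v\le\tau}|B_v|$, and therefore
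\begin{equation}\label{rough}
\|(\U(s,\tau)-e^{-\tau\tilde H})g\|\le\tau^{-3/4}e^{C/\omega}f(s)\|g\| .
\end{equation}
Near the nucleus there is a much better bound.

\begin{lemma}\label{l:local}
For real $s$, $|\rho|\le\sigma_*+1$ and $\omega\tau\le\sigma_*$, as operators on $\mathcal K$,
\[
\|W(\U(s+i\rho,\tau)-e^{-\tau\tilde H})\|\le C\omega f(s)(1+\tau)^2\,e^{\delta\tau+\mathcal V(\rho,\omega\tau)/\omega}.
\]
\end{lemma}

\begin{proof}
Condition on $B_\tau=x$, with $|x|,|y|\le R$. Then $\mathcal I$ is Gaussian, with mean $O(\omega f\tau)$ and variance $O(\omega^2f^2\tau^3)$. The Brownian bridge has nonnegative covariance, and $|\Re F(s+iv)|\le F(iv)=a'(v)$. So the variance of $\Re\mathcal I$ is at most its value at $s=0$, which is $2\mathcal V(\rho,\omega\tau)/\omega$. Thus $\E e^{\Re\mathcal I}\le Ce^{\mathcal V/\omega}$. Tilting the measure by $e^{\Re\mathcal I}$ preserves the covariance and shifts the mean of $\mathcal I$ by $O(\omega^2f^2\tau^3)=O(\omega f\tau^2)$. From $|e^{\mathcal I}-1|\le|\mathcal I|(1+e^{\Re\mathcal I})$ we get
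\[
\E|e^{\mathcal I}-1|\le C\omega f\tau(1+\tau)e^{\mathcal V/\omega}.
\]
Finally, $|W|e^{\tau\Delta}$ has Hilbert--Schmidt norm $C\tau^{-3/4}$.
\end{proof}

\subsection{The dressed state}\label{s:dressed}

The photon number $n$ runs over $\R$ in case (P) and over $\mathbb Z$ in case (M), and $dn$ is Lebesgue or counting measure. For functions of $s$ we write $\hat u(n)=\frac1{2\pi}\int e^{ins}u(s)\,ds$, integrating over $\R$ or over a period. Put
\[
z_n=-\kappa^2+\omega(n+\zeta),\qquad w_n=e^{\Xi(\omega n)/\omega},\qquad N=(\kappa^2-b_1)/\omega .
\]
In case (P) we take $\zeta=i\Lambda$ with $\Lambda\ge1$ to be chosen, and $\lambda=-\kappa^2$. In case (M) we take $\zeta\in[-\frac12,\frac12]$ to be chosen, $\Lambda=0$ and $\lambda=z_0$. For $n\le N$ let $\ell_n=L(\kappa^2-\omega n_+)/\omega$, so that $\ell_0=\sigma_*/\omega$, and define
\[
G_n(s)=\int_0^{\ell_n}e^{z_n\tau}\U(s,\tau)\,d\tau,\qquad G_*(s)=\int_0^{\ell_0}e^{\lambda\tau}\U(s,\tau)\,d\tau .
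\]
In $G_n^0$ and $G_*^0$ the operator $\U(s,\tau)$ is replaced by $e^{-\tau\tilde H}$. We work in the space of $\mathcal K$-valued functions $h$ with $\|h\|_w=\int_{n\le N}w_n\|h_n\|\,dn<\infty$.

\begin{lemma}\label{l:dressed}
For a suitable fixed $\Lambda$ in case {\rm(P)}, and a suitable $\zeta=\zeta(\omega)\to0$ in case {\rm(M)}, there is $h$ with $\|h\|_w\to0$ such that
\begin{equation}\label{Psi}
\Psi(t)=e^{-i\lambda t}G_*(s)g^0+\int_{m\le N}e^{-iz_mt}G_m(s)h_m\,dm
\end{equation}
satisfies $(H(t)-i\partial_t)\Psi=-r$, with $r=r_0+r_1+r_2$,
\[
r_0=e^{-i\lambda t+\lambda\ell_0}\U(s,\ell_0)g^0,\qquad r_1=\int_{m\le N}e^{-iz_mt+z_m\ell_m}\U(s,\ell_m)h_m\,dm,
\]
$r_2(t)\in\mathcal K$, and $\|r_2(t)\|/(1+e^{\Lambda s})$ negligible uniformly in $t$.
\end{lemma}

\begin{proof}
\emph{The matrix of the field.} Let $J_{nm}$ be the Fourier transform of $W(G_m(s)-G_m^0)$ at $n-m$. For each $\tau$, shift the integral over $s$ to $\Im s=\rho$, with $\rho$ given by Lemma~\ref{l:action} for $E=\omega m$, $E'=\omega n$, $\sigma=\omega\tau$. Lemma~\ref{l:local} then gives, for $m\le N$ and all $n$,
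\begin{equation}\label{J}
\frac{w_n}{w_m}\|J_{nm}\|\le C\omega e^{-c|n-m|}\int_0^\infty(1+\tau)^2e^{-(cb_1-\delta)\tau}d\tau\le C\omega e^{-c|n-m|}.
\end{equation}
In case (P) let $J_n^*$ be the Fourier transform of $W(G_*(s)-G_*^0)g^0$ at $n+i\Lambda$. Since $e^{-\Lambda s}f(s)$ is integrable, the same argument gives $w_n\|J_n^*\|\le C_\Lambda\omega e^{-c|n|}$.

For $n\le N$ define
\[
D_n=1+W(\tilde H-z_n)^{-1},\qquad (\mathsf Jh)_n=W\big(G_n^0-(\tilde H-z_n)^{-1}\big)h_n+\int_{m\le N}J_{nm}h_m\,dm .
\]
The first term of $\mathsf J$ has norm $O(e^{-c'/\omega})$, uniformly in $n$. Thus $\|\mathsf J\|_w\le C\omega$. Moreover
\begin{equation}\label{Dinv}
D_n^{-1}=1-W(H-z_n)^{-1},\qquad\|D_n^{-1}\|\le C\big(1+\operatorname{dist}(z_n,\operatorname{spec}H)^{-1}\big).
\end{equation}
The constants in these two bounds are independent of $\Lambda$ if $\Lambda\omega\le1$. For fixed $n$ with $n+\zeta\ne0$ we have $\omega D_n^{-1}-WP/(n+\zeta)\to0$ in norm.

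Now fix $n$ and $m$. By \eqref{FK}, for each $\tau$,
\[
\omega^{-1}W(\U(s,\tau)-e^{-\tau\tilde H})\to F(s)\,W\int_0^\tau e^{-(\tau-v)\tilde H}x_1e^{-v\tilde H}dv .
\]
Lemma~\ref{l:local} with $\rho=0$ and \eqref{conv} allow us to integrate this limit, so
\[
\omega^{-1}J_{nm}g^0\to\hat F(n-m)\,W(\tilde H+\kappa^2)^{-1}x_1\phi .
\]
The same holds for $\omega^{-1}J_n^*$, with $\hat F(n+i\Lambda)$. Since $PW(\tilde H+\kappa^2)^{-1}=-P$, assumption \eqref{dip} gives
\begin{equation}\label{cancel}
\omega^{-1}PJ_{nm}g^0\to0,\qquad\omega^{-1}PJ_n^*\to0 .
\end{equation}

\emph{Case} (P). Here $\|D^{-1}\mathsf J\|_w\le C(\omega+\Lambda^{-1})\le\frac12$ for a large fixed $\Lambda$. So we can solve
\[
D_nh_n+(\mathsf Jh)_n+J_n^*=0\qquad(n\le N),
\]
with $\|h\|_w\le2\|D^{-1}J^*\|_w$. The integrand $w_n\|D_n^{-1}J_n^*\|$ is bounded by $Ce^{-c|n|}$. For fixed $n$ the weight $w_n$ is bounded, and the integrand tends to zero by \eqref{cancel}. Thus $\|h\|_w\to0$. By \eqref{param} the equation for $\Psi$ holds with
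\[
-r_2=e^{i\kappa^2t}(g^0+WG_*^0g^0)+\int_{n>N}e^{-iz_nt}\Big(J_n^*+\int_{m\le N}J_{nm}h_m\,dm\Big)dn .
\]
The first term is negligible, because $g^0+WG_*^0g^0=-We^{-\ell_0(\tilde H+\kappa^2)}\phi$. The second is $e^{\Lambda s}$ times a negligible quantity, by \eqref{J} and \eqref{b1}.

\emph{Case} (M). Let $D_n^\perp=D_n^{-1}$ for $n\ne0$, and $D_0^\perp=1-W(H-\lambda)^{-1}(1-P)$. Put $\mathsf T=D^\perp\mathsf J$. Since $H$ has only one negative eigenvalue, \eqref{J} and \eqref{Dinv} give
\[
\frac{w_n}{w_m}\|\mathsf T_{nm}\|\le C(\omega+\jp n^{-1})e^{-c|n-m|}.
\]
For fixed indices, $\mathsf T_{mk}$ is within $o(1)$ of an operator with range in $\mathbb Cg^0$, and $\mathsf T_{nm}g^0\to0$ by \eqref{cancel}. Hence $\mathsf T_{nm}\mathsf T_{mk}\to0$. With the last display this shows that $\|\mathsf T^2\|_w\to0$ and $\|\mathsf T(g^0\delta_{n0})\|_w\to0$, uniformly in $\zeta$. So the equation $g=g^0\delta_{n0}-\mathsf Tg$ has a solution $g=g^0\delta_{n0}+h$, continuous in $\zeta$, with $\|h\|_w\to0$.

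For $\zeta\neq0$ we have $D_0^{-1}=D_0^\perp+WP/(\omega\zeta)$. Therefore $Dg+\mathsf Jg=0$ provided that
\begin{equation}\label{scalar}
\omega\zeta=\jp{\phi,(\mathsf Jg)_0}.
\end{equation}
This is also true for $\zeta=0$, since then $D_0g^0=0$ and $D_0D_0^\perp u=u$ whenever $u\perp\phi$. The right side of \eqref{scalar} is $o(\omega)$ by \eqref{cancel}. It is real: the kernel of $\U(-s,\tau)$ is the complex conjugate of that of $\U(s,\tau)$, so all $J_{nm}$ have real kernels. The intermediate value theorem gives a root $\zeta=o(1)$. Now $-r_2=\sum_{n>N}e^{-iz_nt}\sum_{m\le N}J_{nm}g_m$, which is negligible as before.
\end{proof}

\subsection{The emitted wave packet}\label{s:packet}

Put
\[
\epsilon=\omega^{\frac14-\nu}e^{-S_*/\omega},\qquad d(s)^2=1-\frac{F(2s)}{F(0)}\in[0,2].
\]
Thus $\mathcal P_\omega$ is a constant times $\epsilon^2$. In case (P), $d(s)^2\ge c'\min(s^2,1)$. In case (M), $d(s)^2=2\sin^2s$.

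For real $s$ and $0\le u\le\sigma_*$ let $\alpha(s,u)=\Im A(s+iu)=\int\cos(ks)\,k^{-1}\sinh(ku)\,d\mathsf m$. Using $1-|\cos ks|\ge\frac12\sin^2ks$ and \eqref{conv}, we find
\begin{equation}\label{alpha}
|\alpha(s,u)|\le\Big(1-\frac{F(0)}{4F_*}d(s)^2\Big)a(u),\qquad|\alpha(s,u)-a(u)|\le Cs^2a(u).
\end{equation}
Let $\ell=L/\omega$ with $L\le\sigma_*$, and $A_v=A(s+iL-i\omega v)$. Integration by parts in \eqref{FK} gives $\mathcal I=iA(s)B^1_\ell-iA_0y_1-i\int_0^\ell A_v\,dB^1_v$. By the Cameron--Martin formula,
\begin{equation}\label{Gir}
\jp{u,\U(s,\ell)g}=e^{\omega^{-1}\int_0^L\alpha(s,u')^2du'}\int g(y)\,e^{-iA_0y_1}\,\E_y[\bar u(Y_\ell)\,\Omega\,M]\,dy .
\end{equation}
Here $|\Omega|=1$, $\Omega$ does not depend on $\tilde V$, and
\[
Y_v=B_v+x(v)e_1,\qquad x(v)=2\int_0^v\Im A_{v'}\,dv',\qquad M=e^{-\int_0^\ell\tilde V(Y_v)dv}.
\]

\emph{The Coulomb factor.} Choose $s_0>0$ so that $\alpha\ge a/2$ for $|s|\le s_0$. For such $s$ and for $L\ge L(\kappa^2/2)$,
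\begin{equation}\label{drift}
x(v)\ge c_2v,\qquad|x(v)-2\alpha(s,L)v|\le C\omega v^2\qquad(0\le v\le\ell),
\end{equation}
where $c_2\le\kappa$ depends only on $F$ and $\kappa$. Let $v_0$ be the last time at which $R+|B_v-y|\ge c_2v/2$. It satisfies $\mathbb P(v_0>v)\le C_Re^{-c_3v}$, with $c_3$ depending only on $c_2$. For $v>v_0$ we have $|Y_v|\ge x(v)/2>R$, and \eqref{H} applies. For $v\le v_0$ we use $|\tilde V|\le\delta$ and $Z/x(v)\le\delta+Cv^{-2}$. Thus, for $1\le v\le\ell$,
\begin{equation}\label{Ups}
\Big|\tilde V(Y_v)+\frac Z{x(v)}\Big|\le\Upsilon(v):=2\delta\,1_{v\le v_0}+C\,\frac{1+|B_v-y|}{v^2}.
\end{equation}
The integral over $[1,\infty)$ of the second term has Gaussian tails. So if $8\delta<c_3$, then $\exp\int_1^\infty\Upsilon$ is square integrable. For $1\le K\le\ell$ define
\[
M_K=\exp\Big(-\int_0^K\tilde V(Y_v)\,dv+\int_K^\ell\frac{Z\,dv}{x(v)}\Big).
\]
By dominated convergence,
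\begin{equation}\label{MK}
\|M\|_{L^2}\le Ce^{\int_1^\ell Z\,dv/x(v)},\qquad\|M-M_K\|_{L^2}\le o_K(1)\,e^{\int_1^\ell Z\,dv/x(v)},
\end{equation}
where $o_K(1)\to0$ as $K\to\infty$, uniformly in $\omega,s,L$ and $|y|\le R$.

The same estimates hold for the constant drift $x(v)=2\mu v$, uniformly in $\mu\in[\kappa/2,\kappa]$. Consider
\[
\mathcal N_\mu(K)=e^{-\mu^2K}\int e^{\mu x_1}e^{-K\tilde H}g^0\,dx=\int g^0(y)\,e^{\mu y_1}\,\E_y\,e^{-\int_0^K\tilde V(B_v+2\mu ve_1)dv}dy .
\]
It follows that $K^{-Z/2\mu}\mathcal N_\mu(K)$ converges as $K\to\infty$, uniformly in $\mu$, to a continuous function of $\mu$. For $\mu<\kappa$ we have
\[
\int e^{\mu x_1}\phi\,dx=\int_0^\infty e^{-(\kappa^2-\mu^2)K}\mathcal N_\mu(K)\,dK .
\]
Substitute $K=u/(\kappa^2-\mu^2)$, and note that $(\kappa^2-\mu^2)^{\nu-Z/2\mu}\to1$ as $\mu\uparrow\kappa$. This shows that the limit \eqref{C} exists and that
\begin{equation}\label{Nlim}
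\lim_{K\to\infty}K^{-\nu}\mathcal N_\kappa(K)=4\pi(2\kappa)^\nu\mathcal C .
\end{equation}

\begin{lemma}\label{l:size}
For all real $t$,
\[
\|r_0(t)\|\le C\omega^{1/2}\epsilon\,e^{-c'd(s)^2/\omega},\qquad\|r_1(t)\|\le C\|h\|_w\,e^{\Lambda s}\,\omega^{1/2}\epsilon\,e^{-c'd(s)^2/\omega}.
\]
In case {\rm(M)} the same bounds hold for the norm $\omega^{3/4}\|u\|_{L^1}+\omega^{-3/4}\|\hat u\|_{L^1}$, where $\hat u$ is the unitary Fourier transform in $x$.
\end{lemma}

\begin{proof}
Let $\beta_m=\kappa^2-\omega m_+$ and $L_m=\omega\ell_m$. The definition of $\Xi$ gives $e^{-S(\beta_m)/\omega}=e^{-S_*/\omega}w_me^{-c|m|}$. So \eqref{Gir}, \eqref{CS} and \eqref{alpha} yield
\begin{multline*}
\|e^{z_m\ell_m}\U(s,\ell_m)g\|\le C\omega^{3/4}e^{-S_*/\omega}\,w_m\|g\|\\
\times\exp\Big(-c|m|-\frac{F(0)d(s)^2}{4F_*\omega}\int_0^{L_m}a^2\Big)\sup_{|y|\le R}\|M\|_{L^2}.
\end{multline*}
The same bound with $m=0$ covers $r_0$.

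Consider case (P). If $\beta_m\le\kappa^2/2$ or $|s|\ge s_0$, the exponential on the second line is at most $e^{-c_4/\omega}$, with $c_4>0$ depending only on $F$ and $\kappa$. Then $M\le e^{\delta\sigma_*/\omega}$ suffices, provided $\delta\sigma_*<c_4/2$. Otherwise \eqref{drift} and \eqref{MK} give
\[
\|M\|_{L^2}\le C\omega^{-Z/2\alpha(s,L_m)}\le C\omega^{-\nu}\,\omega^{-C(s^2+\omega m_+)},
\]
and the last factor is absorbed by half of that exponential.

In case (M), $M=1$ and $L_m\ge L(b_1)$. The $L^1$ bound follows from \eqref{Gir}. Apart from its gauge factors, $\U(s,\ell)$ is the multiplier $\exp(-\int_0^\ell(p+A_ve_1)^2dv)$. Its $L^1$ norm is at most $C\ell^{-3/2}\exp(\omega^{-1}\int_0^L\alpha^2)$, which gives the bound on the Fourier transform.
\end{proof}

\begin{lemma}\label{l:packet}
For fixed $\xi\in\R$ and $t=\xi/\sqrt\omega$,
\[
U_0(0,t)r_0(t)=4\pi\mathcal C\mathcal Q\,\omega^{-\nu}u_\xi+o(\omega^{1/2}\epsilon)\quad\text{in }L^2,
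\]
where
\[
\hat u_\xi(\sqrt\omega\,q)=(2\pi)^{-3/2}\exp\Big(-\frac{S_*}\omega-\frac{iX_*q_1}{\sqrt\omega}-\sigma_*|q|^2-2\kappa q_1\xi-\kappa F_*\xi^2\Big).
\]
\end{lemma}

\begin{proof}
Here $s=\sqrt\omega\,\xi$ and $L=\sigma_*$. By \eqref{alpha}, $x(v)=(1+O(\omega))X(\omega v)/\omega$. So for fixed $K$,
\begin{equation}\label{coul}
\exp\int_K^{\ell_0}\frac{Z\,dv}{x(v)}=(1+o(1))\,\mathcal Q\,(2\kappa K\omega)^{-\nu}.
\end{equation}
By \eqref{MK} and \eqref{CS}, replacing $M$ by $M_K$ in \eqref{Gir} changes $r_0$ by at most $o_K(1)\,\omega^{1/2}\epsilon$. After this replacement the evolution for $v>K$ is free, apart from the scalar \eqref{coul}. The Fourier transform of $U_0(0,t)r_0(t)$ then becomes \eqref{coul} times
\begin{equation}\label{prod}
e^{i\mathcal S(p,\,s+i\sigma_*)/\omega}\;e^{\int_0^K(p+A_ve_1)^2dv}\;\hat g_K(p),
\end{equation}
where
\[
\mathcal S(p,s')=\int_0^{s'}\big((p+Ae_1)^2+\kappa^2\big),\qquad g_K=e^{-iA_Kx_1}\,\U(s+i\sigma_*-i\omega K,K)\,g^0 .
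\]
In case (M) there is a further scalar $1+o(1)$, since $\lambda+\kappa^2=o(\omega)$.

As $\omega\to0$ we have $A_v\to i\kappa$ on $[0,K]$, and \eqref{FK} shows that $g_K\to e^{\kappa x_1}e^{-K\tilde H}g^0$ in $L^1$. So at $p=\sqrt\omega\,q$ the product of the last two factors in \eqref{prod} tends to $(2\pi)^{-3/2}\mathcal N_\kappa(K)$, and it is bounded by $C_Ke^{2K\omega|q|^2}$. For the first factor we use
\[
\mathcal S(0,i\sigma_*)=iS_*,\qquad A(i\sigma_*)=i\kappa,\qquad A'(i\sigma_*)=F_*,\qquad\int_0^{i\sigma_*}A=-\frac{X_*}2 .
\]
Taylor expansion shows that it equals $(2\pi)^{3/2}\hat u_\xi(p)$ times $\exp(i\sqrt\omega\,\xi|q|^2+O(\sqrt\omega(1+|q|)))$. Apply dominated convergence in $q$. Then let $K\to\infty$, using \eqref{Nlim} and \eqref{coul}.
\end{proof}

Integration over $t$ produces the packet
\[
\eta=4\pi i\,\mathcal C\mathcal Q\,\omega^{-\nu-1/2}\int_\R u_\xi\,d\xi .
\]
The integral converges in norm because $\sigma_*F_*>\kappa$. Evaluating it gives
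\begin{equation}\label{eta}
\hat\eta(\sqrt\omega\,q)=i\mathcal C\mathcal Q\sqrt{\frac2{\kappa F_*}}\;\omega^{-\nu-\frac12}\,e^{-S_*/\omega}\,e^{-iX_*q_1/\sqrt\omega}\,e^{-\sigma_\parallel q_1^2-\sigma_*(q_2^2+q_3^2)} .
\end{equation}
In particular $\|\eta\|^2=|\mathcal C|^2\mathcal P_\omega$.

\subsection{Ionization by a pulse: proof of Theorem~\ref{t1}}

\emph{Asymptotic states.} Along a solution, $\frac d{dt}\jp H=2\omega F\jp{p_1}$ and $\frac d{dt}\|x\psi\|\le2\|\nabla\psi\|$. Since $F$ is integrable, Gronwall's inequality gives, uniformly in $\omega$,
\begin{equation}\label{mom}
\|U(t,t')u\|_{H^1}\le C\|u\|_{H^1},\qquad\|xU(t,t')u\|\le\|xu\|+C|t-t'|\,\|u\|_{H^1}.
\end{equation}
Our solution is $\psi(t)=e^{i\kappa^2t}\phi+i\int_{-\infty}^tU(t,t')\,\omega F(\omega t')\,x_1\phi\,e^{i\kappa^2t'}dt'$. Hence $\|x\psi(t)\|\le C(|t|+\omega^{-1})$, and Cook's argument gives the existence of $\psi_+$ and the bounds
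\begin{equation}\label{cook}
\begin{aligned}
\|\psi(t)-e^{i\kappa^2t}\phi\|&\le Ce^{-c's^2}&&(t\le0),\\
\|e^{iHt}\psi(t)-\psi_+\|&\le C\omega^{-1}e^{-c's^2}&&(t\ge0).
\end{aligned}
\end{equation}
In the same way $e^{iHt}U(t,0)\eta$ has a limit $\eta_+$, and is within $o(\epsilon)$ of it for $s\ge\log(1/\omega)$.

\emph{Motion of the packet.} Let $\hat u(p)=\omega^{-3/4}e^{-iX_*p_1/\omega}\hat j(p/\sqrt\omega)$, with $j$ a fixed Gaussian. Then
\[
|U_0(t,0)u|(x)=\omega^{3/4}\,\big|e^{is\Delta}j\big|\Big(\sqrt\omega\,\big(x-\omega^{-1}\mathsf X(s)e_1\big)\Big),\qquad\mathsf X(s)=X_*+2\int_0^sA .
\]
We have $\int_0^sA=\int k^{-2}(1-\cos ks)\,d\mathsf m\ge0$, so $\mathsf X(s)\ge X_*$: the packet does not return to the nucleus. By \eqref{H}, for $|s|\le3\log(1/\omega)$,
\[
\big\|\big(V+Z\omega/\mathsf X(s)\big)U_0(t,0)u\big\|\le C\omega^{3/2}(1+|s|).
\]
Duhamel's formula gives, uniformly for these $s$,
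\begin{equation}\label{dollard}
U(t,0)u=e^{i\vartheta(s)}U_0(t,0)u+o(1),\qquad\vartheta(s)=\int_0^s\frac{Z\,ds'}{\mathsf X(s')} .
\end{equation}
In particular, Lemma~\ref{l:packet} remains true with $U(0,t)$ in place of $U_0(0,t)$.

\emph{Comparison with the dressed state.} Let $t_-=-\omega^{-3}$, $t_+=\omega^{-5/3}$ and $I=[t_+,3t_+]$. Let $\Psi^0$ be \eqref{Psi} with $G_*^0,G_m^0$ in place of $G_*,G_m$. It satisfies $\|\Psi^0(t)\|\le C(1+e^{\Lambda s})$. By \eqref{rough} and the Gaussian decay of $f$, the difference $\Psi-\Psi^0$ is negligible at $t_-$ and on $I$. Also $G_*^0g^0-\phi$ and $e^{\Lambda\omega t_-}$ are negligible. With \eqref{cook}, this shows that $\psi(t_-)-\Psi(t_-)$ is negligible.

By Lemmas~\ref{l:dressed} and~\ref{l:size}, the integral of $\|r_1\|+\|r_2\|$ over $[t_-,3t_+]$ is $o(\epsilon)$. Lemmas~\ref{l:size} and~\ref{l:packet} and dominated convergence then give, uniformly for $t\in I$,
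\[
\psi(t)-\Psi(t)=i\int_{t_-}^tU(t,t')r(t')\,dt'+o(\epsilon)=U(t,0)\eta+o(\epsilon).
\]
Therefore
\begin{equation}\label{compare}
e^{iHt}\Psi^0(t)=\psi_+-\eta_++o(\epsilon)\qquad(t\in I).
\end{equation}

Let $0<b\le b_1/2$ and $\Pi=1_{[-b,\infty)}(H)$. Apply $\Pi$ to the left side of \eqref{compare}, and average over $t\in\R$ with the density $\pi^{-1/2}\omega\,e^{-\omega^2(t-2t_+)^2}$. Times outside $I$ contribute $O(e^{-c'\omega^{-4/3}})$. The function $\Psi^0$ is an absolutely convergent superposition of terms $e^{-izt}v$ with $\Re z\le-b_1$ and $0\le\Im z\le\Lambda\omega$. The average of $\Pi e^{i(H-z)t}$ is
\[
\Pi\,e^{2it_+(H-z)}\,e^{-(H-z)^2/4\omega^2},
\]
whose norm is at most $C\exp(2\Lambda\omega^{-2/3}-b_1^2/16\omega^2)$. So the whole average is negligible, and \eqref{compare} gives
\begin{equation}\label{final}
\Pi\psi_+=\Pi\eta_++o(\epsilon).
\end{equation}

\emph{The energy distribution.} If $\mathcal C=0$, then $\eta=0$ and we are done. Otherwise take $t_1=s_1/\omega$ with $s_1=2\log(1/\omega)$, and $\tau=O(1/\omega)$. Near $s_1$, $A$ equals $A(\infty)$ up to any power of $\omega$. So \eqref{dollard} gives
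\begin{align*}
\jp{\eta_+,e^{-iH\tau}\eta_+}&=\jp{U(t_1,0)\eta,U(t_1+\tau,0)\eta}+o(\epsilon^2)\\
&=e^{i\vartheta(s_1+\omega\tau)-i\vartheta(s_1)}\int e^{-i\tau(p+A(\infty)e_1)^2}|\hat\eta(p)|^2dp+o(\epsilon^2).
\end{align*}
We now use \eqref{eta} and L\'evy's continuity theorem. If $A(\infty)>0$, take $\tau$ fixed. The law of $H$ in the normalized state $\eta_+$ converges to the point mass at $A(\infty)^2$. If $A(\infty)=0$, take $\omega\tau$ fixed. Since $\mathsf X(s)\to X_\infty$, the law of $H/\omega$ converges to that of $|q|^2-Z/X_\infty$, which has no atoms. Together with \eqref{final} and $\|\eta_+\|^2=|\mathcal C|^2\mathcal P_\omega$, this proves Theorem~\ref{t1}.\qed

\subsection{Exponential decay in a periodic field: proof of Theorem~\ref{t2}}

Let $T=2\pi/\omega$, $t_k=(k-\frac14)T$ and $I_k=[t_k,t_{k+1}]$. Here $\lambda$ is real, and $\Psi=e^{-i\lambda t}\Phi(t)$ with $\Phi$ periodic. By \eqref{Gir} and \eqref{conv}, for $\tau\le\ell_m$,
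\[
\|\jp x^2e^{z_m\tau}\U(s,\tau)g\|\le C(1+\tau)^2e^{-2b_1\tau/3}\|g\| .
\]
For fixed $\tau$, $\U(s,\tau)g^0\to e^{\tau\Delta}g^0$ in this weighted norm, uniformly in $s$. Hence
\begin{equation}\label{Phi}
\sup_t\|\jp x^2(\Phi(t)-\phi)\|\to0 .
\end{equation}
Put $\tilde r=r_0+r_1$ and $\mathbf r=\omega^{3/4}\|\tilde r\|_{L^1}+\omega^{-3/4}\|\hat{\tilde r}\|_{L^1}$. By Lemma~\ref{l:size}, $\int_{I_k}\mathbf r\,dt\le C\epsilon$. The propagator $U_0(t,t')$ preserves the $L^1$ norm of the Fourier transform, and maps $L^1$ to $L^\infty$ with norm $C|t-t'|^{-3/2}$. Therefore
\begin{equation}\label{disp}
\begin{aligned}
\|U_0(t,t')\tilde r(t')\|_{L^\infty}&\le C\omega^{3/4}\,\mathbf r(t')\,\jp{\omega(t-t')}^{-3/2},\\
|\jp{\tilde r(t),U_0(t,t')\tilde r(t')}|&\le C\,\mathbf r(t)\,\mathbf r(t')\,\jp{\omega(t-t')}^{-3/2}.
\end{aligned}
\end{equation}

Let $\psi(t)=U(t,t_0)\Psi(t_0)$. Then $\psi(0)=\phi+o(1)$, so by unitarity it suffices to study $\psi$. In the spirit of \cite{SW} we write
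\[
\psi=\theta(t)\Psi+\chi,\qquad\dot\theta=e^{i\lambda t}\jp{\phi,\chi},\qquad\theta(t_0)=1 .
\]
The condition on $\dot\theta$ is the linear equation $\dot\theta+\jp{\phi,\Phi}\theta=e^{i\lambda t}\jp{\phi,\psi}$. It determines $\theta$, and by \eqref{Phi} it gives $|\theta|\le2$. With $\mathcal Gu(t)=i\int_{t_0}^tU_0(t,t')u(t')\,dt'$ we obtain
\begin{equation}\label{chi}
\chi=\chi_0+\mathcal G(\theta r_2-V_1\chi),\qquad\chi_0=\mathcal G(\theta\tilde r),\qquad V_1(t)=V-i\Phi(t)\jp{\phi,\cdot\,}.
\end{equation}
Fix $K\ge1$; all estimates below are uniform in $K$. Let $|u|_\pm$ be the norm of $\jp x^{\pm2}u$ in $L^2([t_0,t_K]\times\R^3)$. Put $\theta_k=\theta(t_k)$, $\Theta_k=\sup_{I_k}|\theta|$ and $\Sigma_K=\sum_{0\le k<K}|\theta_k|^2$.

\emph{Rescattering is small.} The norm of $\jp x^{-2}U_0(t,t')\jp x^{-2}$ is at most $C\jp{t-t'}^{-3/2}$. By Young's inequality,
\begin{equation}\label{smooth}
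|\mathcal Gu|_-\le C|u|_+,\qquad\|\mathcal Gu(t_K)\|\le C|u|_+ ,
\end{equation}
where the second bound follows by expanding the square of the norm. The kernel of $U_0(t,t')$ differs from that of $e^{i(t-t')\Delta}$ by a phase of size $O(\omega|t-t'|(|x|+|y|)+\omega^2|t-t'|^3)$. So for fixed $t-t'\ne0$ the weighted difference tends to zero in Hilbert--Schmidt norm, uniformly in $t'$. By dominated convergence, $\mathcal G$ tends in norm, from $|\cdot|_+$ to $|\cdot|_-$, to the Duhamel operator $\mathcal G^0$ of $-\Delta$.

Under the hypotheses of Theorem~\ref{t2}, the limiting absorption principle \cite{Ag,JK} states that
\[
\sup_{\Im z>0}\|\jp x^{-2}(H-z)^{-1}(1-P)\jp x^{-2}\|<\infty .
\]
The weighted resolvent of $H-iP$ is then bounded in the upper half plane. By Plancherel's theorem, the Duhamel operator $\mathcal G^1$ of $H-iP$ is bounded from $|\cdot|_+$ to $|\cdot|_-$. Thus $1+\mathcal G^0(V-iP)$ has the bounded inverse $1-\mathcal G^1(V-iP)$ in the norm $|\cdot|_-$. By \eqref{Phi}, $1+\mathcal GV_1$ also has a uniformly bounded inverse for small $\omega$.

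The first bound in \eqref{disp} and Young's inequality for sequences give $|\chi_0|_-^2\le C\omega^{3/2}T\epsilon^2\sum_{k<K}\Theta_k^2$. Since $r_2$ is negligible and compactly supported, \eqref{chi} and \eqref{smooth} yield
\begin{equation}\label{resc}
|\chi|_-^2+\|(\chi-\chi_0)(t_K)\|^2\le C\omega^{1/2}\epsilon^2\sum_{k<K}\Theta_k^2 .
\end{equation}
Moreover $\sum_{k<K}\sup_{I_k}|\theta-\theta_k|^2\le T\int|\dot\theta|^2\le CT|\chi|_-^2$. As $\epsilon$ is exponentially small, it follows that
\begin{equation}\label{slow}
\sum_{k<K}\Theta_k^2\le3\Sigma_K,\qquad\sum_{k<K}\sup_{I_k}|\theta-\theta_k|^2=o(\Sigma_K).
\end{equation}

\emph{The emitted norm.} Let $\eta_k=i\int_{I_k}U_0(0,t)\tilde r(t)\,dt$. By periodicity,
\[
\hat\eta_k(p)=e^{ikT(p^2+F_0^2/2-\lambda)}\hat\eta_0(p),
\]
and by \eqref{disp}, $|\jp{\eta_0,\eta_j}|\le C\epsilon^2\jp j^{-3/2}$. The interval $I_0$ contains two field maxima, $s=0$ and $s=\pi$. Apply Lemmas~\ref{l:size} and~\ref{l:packet} at the first, and their mirror images at the second. This gives $\eta_0=\eta+\eta_-+o(\epsilon)$. The modulus of $\hat\eta_-$ is that of \eqref{eta} with $\mathcal C_-$ in place of $\mathcal C$, and $\eta_-$ is centered at $-(X_*+4F_0)e_1/\omega$. For fixed $j$, the cross terms between $\eta$ and $\eta_-$ in $\jp{\eta_0,\eta_j}$ are $o(\epsilon^2)$ by the Riemann--Lebesgue lemma. Since $T(\lambda+\kappa^2)\to0$,
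\[
\jp{\eta_0,\eta_j}=(\mathcal C^2+\mathcal C_-^2)\,\mathcal P_\omega\,\E\,e^{2\pi ij(|q|^2+n_0)}+o(\epsilon^2).
\]
The expectation is $O(\jp j^{-3/2})$. Poisson summation therefore gives $\sum_j\jp{\eta_0,\eta_j}=\Gamma T+o(\epsilon^2)$, with $\Gamma$ as in \eqref{Gamma}. Because $\mathcal C>0$, $\Gamma T$ is comparable to $\epsilon^2$.

By \eqref{disp} and \eqref{slow}, we may replace $\theta$ by $\theta_k$ on $I_k$ in $\chi_0(t_K)$, with an error $o(\epsilon\Sigma_K^{1/2})$. For fixed $j$, the sum of $\overline{\theta_k}\theta_{k+j}$ over $0\le k,k+j<K$ equals $\Sigma_K+o(\Sigma_K)+O(|j|)$. For every $j$ its modulus is at most $\Sigma_K$. Summing against $\jp{\eta_0,\eta_j}$ and using \eqref{resc}, we find
\[
\|\chi(t_K)\|^2=(1+o(1))\,y_K+o(1),\qquad y_K:=\Gamma T\,\Sigma_K .
\]

\emph{Conservation of probability.} By \eqref{disp}, $\|\chi_0\|_{L^\infty}=o(1)$. With \eqref{Phi} and \eqref{resc} this gives $\jp{\Psi,\chi}(t_K)=o(1+y_K)$. Since $\|\psi\|=1+o(1)$, we conclude first that $y_K$ is bounded, and then that
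\[
|\theta_K|^2=1-y_K+o(1)\qquad\text{uniformly in }K\ge0 .
\]
Thus $y_{K+1}-y_K=\Gamma T\,(1-y_K+o(1))$, with $y_0=0$. Solving this recursion gives
\[
|\theta_K|^2=(1-\Gamma T)^K+o(1)=e^{-\Gamma KT}+o(1),
\]
again uniformly in $K$. On $I_K$ the product $\jp{\Psi,\psi}$ varies by at most $C\int_{I_K}\|r\|\,dt=o(1)$, and at $t_K$ it equals $\theta_K+o(1)$. By \eqref{Phi}, $|\jp{\phi,\psi(t)}|=|\theta_K|+o(1)$ on $I_K$. This proves Theorem~\ref{t2}.\qed

\section{Concluding remarks}

The potential enters Theorem~\ref{t1} only through $\kappa$, $Z$ and $\mathcal C$, and Theorem~\ref{t2} only through $\kappa$, $\mathcal C$ and $\mathcal C_-$. The source of this universality is the strict gain in Lemma~\ref{l:action}. Because of it, intermediate bound states do not affect the leading term, even at values of $\gamma$ for which their populations may exceed the ionization probability. In \eqref{Gamma}, $\varrho(u)$ is proportional to $\sqrt u$ at small $u>0$. So the rate has a square root cusp whenever $n\omega$ crosses the shifted threshold $\kappa^2+F_0^2/2$. This is the counterpart of the resonance structure found in \cite{CLR}.

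Two limits of the formulas can be compared with earlier work. For the ground state of hydrogen and $\gamma\to0$, the prefactor in \eqref{main} reduces to that obtained by integrating the static rate $16\mathcal F^{-1}e^{-4/(3\mathcal F)}$ of \cite{HS}, with $\mathcal F=\omega F(\omega t)$, across the central maximum. For a long pulse with $A(\infty)=0$ and large $\gamma$, one has $Z/X_\infty\approx\nu$ and $\sigma_\parallel\approx\log(2\gamma/e)$. The ionized fraction in \eqref{dist} is then $(2\gamma/e)^{-2\nu}$ up to logarithms. This agrees with the additional Coulomb factor of Popruzhenko, Mur, Popov and Bauer \cite{PMPB}, and with its interpretation \cite{KDY} as the capture into Rydberg states observed in \cite{Nu}. These comparisons are checks on the constants, since our error terms are not claimed to be uniform as $\gamma\to0$ or $\gamma\to\infty$.

Some problems remain open. For a Coulomb tail in a strictly periodic field, the emitted electron can return after many cycles and resonate with Rydberg states, and we do not expect \eqref{Gamma} to hold at every frequency. For elliptic polarization or a general carrier phase, the path under the barrier leaves real space, and \eqref{Gir} would have to be replaced by an argument that uses analyticity of the potential. Atoms with several electrons are not treated here.

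\begin{thebibliography}{99}\small
\bibitem{Y} K. Yajima, Resonances for the AC-Stark effect, Commun. Math. Phys. {\bf87} (1982) 331.
\bibitem{GY} S. Graffi and K. Yajima, Exterior complex scaling and the AC-Stark effect in a Coulomb field, Commun. Math. Phys. {\bf89} (1983) 277.
\bibitem{SW} A. Soffer and M. I. Weinstein, Nonautonomous Hamiltonians, J. Stat. Phys. {\bf93} (1998) 359.
\bibitem{K} L. V. Keldysh, Ionization in the field of a strong electromagnetic wave, Sov. Phys. JETP {\bf20} (1965) 1307.
\bibitem{PPT} A. M. Perelomov, V. S. Popov and M. V. Terent'ev, Ionization of atoms in an alternating electric field, Sov. Phys. JETP {\bf23} (1966) 924.
\bibitem{PP} A. M. Perelomov and V. S. Popov, Ionization of atoms in an alternating electric field III, Sov. Phys. JETP {\bf25} (1967) 336.
\bibitem{Po} V. S. Popov, Tunnel and multiphoton ionization of atoms and ions in a strong laser field (Keldysh theory), Phys. Usp. {\bf47} (2004) 855.
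\bibitem{KMPP} B. M. Karnakov, V. D. Mur, S. V. Popruzhenko and V. S. Popov, Current progress in developing the nonlinear ionization theory of atoms and ions, Phys. Usp. {\bf58} (2015) 3.
\bibitem{CLR} O. Costin, J. L. Lebowitz and A. Rokhlenko, Exact results for the ionization of a model quantum system, J. Phys. A {\bf33} (2000) 6311.
\bibitem{CLS} O. Costin, J. L. Lebowitz and C. Stucchio, Ionization in a 1-dimensional dipole model, Rev. Math. Phys. {\bf20} (2008) 835.
\bibitem{CLT} O. Costin, J. L. Lebowitz and S. Tanveer, Ionization of Coulomb systems in $\R^3$ by time periodic forcings of arbitrary size, Commun. Math. Phys. {\bf296} (2010) 681.
\bibitem{FKS} A. Fring, V. Kostrykin and R. Schrader, Ionization probabilities through ultra-intense fields in the extreme limit, arXiv:quant-ph/9707059.
\bibitem{HS} E. Harrell and B. Simon, The mathematical theory of resonances whose widths are exponentially small, Duke Math. J. {\bf47} (1980) 845.
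\bibitem{Ma} A. Martinez, Precise exponential estimates in adiabatic theory, J. Math. Phys. {\bf35} (1994) 3889.
\bibitem{Ne} G. Nenciu, Linear adiabatic theory. Exponential estimates, Commun. Math. Phys. {\bf152} (1993) 479.
\bibitem{JKP} A. Joye, H. Kunz and C.-E. Pfister, Exponential decay and geometric aspect of transition probabilities in the adiabatic limit, Ann. Phys. {\bf208} (1991) 299.
\bibitem{HJ} G. A. Hagedorn and A. Joye, Time development of exponentially small non-adiabatic transitions, Commun. Math. Phys. {\bf250} (2004) 393.
\bibitem{CS} R. Carmona and B. Simon, Pointwise bounds on eigenfunctions and wave packets in $N$-body quantum systems V, Commun. Math. Phys. {\bf80} (1981) 59.
\bibitem{Si} B. Simon, \emph{Functional Integration and Quantum Physics}, Academic Press, 1979.
\bibitem{Ag} S. Agmon, Spectral properties of Schr\"odinger operators and scattering theory, Ann. Scuola Norm. Sup. Pisa {\bf2} (1975) 151.
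\bibitem{JK} A. Jensen and T. Kato, Spectral properties of Schr\"odinger operators and time-decay of the wave functions, Duke Math. J. {\bf46} (1979) 583.
\bibitem{PMPB} S. V. Popruzhenko, V. D. Mur, V. S. Popov and D. Bauer, Strong field ionization rate for arbitrary laser frequencies, Phys. Rev. Lett. {\bf101} (2008) 193003.
\bibitem{KDY} M. Klaiber, J. Dan\v ek, E. Yakaboylu, K. Z. Hatsagortsyan and C. H. Keitel, Strong-field ionization via high-order Coulomb corrected strong-field approximation, arXiv:1609.07018.
\bibitem{Nu} T. Nubbemeyer, K. Gorling, A. Saenz, U. Eichmann and W. Sandner, Strong-field tunneling without ionization, Phys. Rev. Lett. {\bf101} (2008) 233001.
\end{thebibliography}

\end{document}
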